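\documentclass[12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{pro}{Proposition}[section]
\newtheorem{teo}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cN}{{\mathcal N}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Abelian actions without finite orbits]
{Abelian actions without finite orbits on manifolds of non-vanishing Euler characteristic}
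\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{MSC-class. Primary: 37C85, 37C25; Secondary: 55M20, 57R25, 57S17, 57S25}

\maketitle

\section*{Abstract}
We construct abelian groups of $C^{\infty}$ diffeomorphisms without finite orbits on every
sphere of sufficiently large even dimension, and on closed balls of infinitely many dimensions.
More generally, such groups exist on every compact manifold of large even dimension and even
Euler characteristic. Thus the finite orbit theorems of Franks, Handel, Parwani and Rib\'{o}n
for surfaces do not extend to higher dimension, even in class $C^{\infty}$.

On the same manifolds, the smallest orbit of a pair of commuting $C^{\infty}$ diffeomorphisms
can be arbitrarily large.

\section{Introduction}
Let $M$ be a compact manifold with $\chi(M) \neq 0$. By a theorem of Fuller \cite{Fuller},
every homeomorphism of $M$ has a periodic orbit, of period bounded in terms of the Betti
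numbers of $M$. Is the Euler characteristic still an obstruction if one homeomorphism is
replaced with a family of commuting ones?

For surfaces there is a long series of positive answers. Lima \cite{Lima} and Plante
\cite{Plante} found global fixed points for connected abelian and nilpotent Lie groups. Bonatti
\cite{Bon-s2, Bon-com} treated commuting diffeomorphisms close to the identity, and Druck, Fang
and Firmo \cite{DFF} treated the nilpotent case on the sphere. Franks, Handel and Parwani
\cite{FHPs, FHPg} removed the hypothesis of closeness to the identity for abelian groups.
Finally, Rib\'{o}n \cite{Rib-s2, Rib} proved that any locally nilpotent group of $C^{1}$
diffeomorphisms of a compact surface $S$ with $\chi(S) \neq 0$ has a finite orbit, and that the
size of the smallest orbit is bounded in terms of $\chi(S)$. The group does not need to be
finitely generated.

Much less is known in higher dimension. There are theorems on common zeros of commuting vector
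fields in dimensions $3$ and $4$ under additional hypotheses \cite{Bon-an, BS}. Global fixed
points can not be expected for discrete groups, since some finite groups, including abelian
ones, act on discs without fixed points \cite{FR, Oliver}. However, Mundet i Riera
\cite{Mun, Mun2} showed that if $\chi(M) \neq 0$ then every finite group acting on $M$ has an
orbit whose size is bounded in terms of $M$. So cyclic groups, finite groups and abelian
groups of surface diffeomorphisms all have orbits of uniformly bounded size.

We show that both the existence of a finite orbit and the uniform bound fail for smooth abelian
actions in high dimension. In section \ref{subsec:petrie} we define an even number $n_{0}$ and
an infinite set $\cD$ of even numbers. We say that a compact connected smooth manifold $M$,
possibly with boundary, is {\it admissible} if its dimension $n$ is even, $n \geq n_{0}$, and
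either $\chi(M)$ is even or $n \in \cD$. For instance, the sphere $\Sph^{n}$ is admissible for
every even $n \geq n_{0}$, and the closed ball is admissible in infinitely many dimensions. We
denote by $\Diff_{0}^{\infty}(M)$ the group of $C^{\infty}$ diffeomorphisms that are smoothly
isotopic to the identity.

\begin{thmx}
\label{teo:A}
Let $M$ be an admissible manifold. Then there exists a countable abelian subgroup of
$\Diff_{0}^{\infty}(M)$ that has no finite orbit.
\end{thmx}

\begin{thmx}
\label{teo:B}
Let $M$ be an admissible manifold and $m \in {\mathbb N}$. Then there exist commuting
diffeomorphisms $f, g \in \Diff_{0}^{\infty}(M)$ such that every orbit of
$\langle f, g \rangle$ has more than $m$ elements.
\end{thmx}

The manifold in Theorem \ref{teo:B} does not depend on $m$. A limit of the examples provides
the next result.

\begin{thmx}
\label{teo:C}
Let $M$ be an admissible manifold. Then there exist commuting homeomorphisms $f, g$ of $M$ such
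that $\langle f, g \rangle$ has no finite orbit. They are $C^{\infty}$ diffeomorphisms outside
of a totally disconnected compact invariant set.
\end{thmx}

Only even dimensions are of interest for closed manifolds, since in odd dimension there are
flows without singular points. The number $n_{0}$ comes from the one fixed point actions of
finite groups on spheres discovered by Petrie \cite{Petrie}, in the version of Laitinen and
Morimoto \cite{LM}, and we do not estimate it.

The group in Theorem \ref{teo:A} is not finitely generated if $\chi(M) \neq 0$. We do not know
whether a finitely generated abelian group of $C^{\infty}$ diffeomorphisms of such a manifold
always has a finite orbit. Theorem \ref{teo:B} shows that, if it does, the size of that orbit
is not controlled by the manifold and the number of generators.

\section{Outlook of the paper}
Our groups are generated by two kinds of elements. First, there is a dense subgroup of the flow
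of a vector field $Y$. It makes the orbit of every regular point of $Y$ infinite. Second, there
are commuting diffeomorphisms preserving $Y$, whose task is to move its singular points.

A finite abelian group $\Gamma$ acting on a sphere with one fixed point yields an action on
$\R^{d}$ without fixed points that is linear near infinity. We consider it as an action of
$\Z^{2}$. Unlike the action of $\Gamma$, the linear action of $\Z^{2}$ can be deformed to the
trivial one through commuting rotations. So it can be cut off and inserted around a singular
point of $Y$, which is then replaced with several orbits of singular points, each with at least
$3$ elements.

The main difficulty is to repeat this operation. The stabilizer of a new singular point acts
non-trivially around it, and any further generator must preserve the fixed point set of the
stabilizer. This set has smaller dimension, so a direct iteration stops after finitely many
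steps, in agreement with Mundet i Riera's theorem. In section \ref{sec:model} we recover the
lost dimensions. We construct an invariant vector field that has a compactly supported first
integral on every stratum of the action of $\Gamma$. These first integrals allow us to deform
the action of $\Z^{2}$, without changing the vector field, so that every stabilizer becomes
trivial near its singular point.

The new singular points can have negative index. In section \ref{sec:replace} we deal with this
by replacing them with closed submanifolds of singular points of the appropriate Euler
characteristic. Then the operation can be iterated indefinitely in a fixed dimension. The nested
construction that results is in the spirit of the one of Bowen and Franks \cite{BF} for a
diffeomorphism of the disc. We obtain Theorem \ref{teo:A} by using two new generators at every
step (section \ref{sec:A}), and Theorems \ref{teo:B} and \ref{teo:C} by using always the same
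two (section \ref{sec:B}).

\section{Preliminaries}
Manifolds, functions, vector fields and actions are $C^{\infty}$ unless otherwise stated.

\subsection{Vector fields}
We denote by $\Sing(Y)$ the set of zeros of a vector field $Y$ and by $\exp(tY)$ its flow. If
$\Sing(Y)$ is compact and disjoint from the boundary, $\ind(Y)$ stands for the sum of the
Poincar\'{e}--Hopf indices of a generic compactly supported perturbation of $Y$.

\begin{defi}
Let $d$ be even. We identify $\R^{d}$ with $\C^{d/2}$ and denote by $B^{d}$ the open unit ball.
The {\it Hopf vector field} $J$ is the generator of the flow $z \mapsto e^{2 \pi i t} z$. We
use the same notation for the vector field $(0,J)$ on a product $Q \times B^{d}$.
\end{defi}

\begin{rem}
\label{rem:tangent}
Let $R$ be a compact manifold. A vector field on $R$ that is tangent to $\partial R$ and has no
zeros on $\partial R$ has index $\chi(R)$. Indeed, along $\partial R$ it is homotopic to the
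outward normal through non-singular vector fields. Such a vector field exists if $\dim R$ is
even, since then every component of $\partial R$ has vanishing Euler characteristic. It can be
chosen with finitely many zeros and tangent to all the levels of a collar of $\partial R$.
\end{rem}

\begin{lem}
\label{lem:hopf}
Let $W$ be a connected manifold without boundary, $\dim W \geq 2$, and let $X$ be a vector field
on $W$ with $\Sing(X)$ compact. Let $R \subset W$ be a compact submanifold of codimension $0$
such that $W \setminus R$ is connected. Let $Z$ be a vector field defined near $R$, with
$\Sing(Z)$ contained in the interior of $R$ and $\ind(Z) = \ind(X)$. Then there exists a vector
field on $W$ that is equal to $Z$ near $R$, is equal to $X$ outside of a compact set and has no
zeros in $W \setminus R$.
\end{lem}
\begin{proof}
A generic vector field with the first two properties has finitely many zeros in
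$W \setminus R$, and the sum of their indices is $\ind(X) - \ind(Z) = 0$. By connectedness, they
lie in the interior of a closed disc embedded in $W \setminus R$. They can be removed by a
modification in this disc, by Hopf's degree theorem (cf. \cite{Milnor}).
\end{proof}

\subsection{Actions commuting with a flow}
The notions in this subsection are needed for Theorems \ref{teo:B} and \ref{teo:C}, where a flow
and an action of $\Z^{2}$ have to be merged into a single action of $\Z^{2}$.

\begin{defi}
\label{def:nonres}
Let $L$ be a group isomorphic to $\Z^{2}$. A morphism $\lambda: L \to \R$ is {\it irrational} if
$\lambda(v) \notin \Q$ for any $v \neq 0$. Let $\alpha$ be an action of $L$ that preserves a
complete vector field $Y$. We define the action $\alpha^{\lambda}$ by
\[ \alpha^{\lambda}(v) = \exp(\lambda(v) Y) \circ \alpha(v). \]
We denote by $E(\alpha)$ the set of points whose $\alpha$-orbit is infinite. The pair
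$(Y,\alpha)$ is {\it non-resonant} if every point of $E(\alpha)$ has infinite
$\alpha^{\lambda}$-orbit for every irrational $\lambda$.
\end{defi}

\begin{rem}
\label{rem:E}
The set $E(\alpha)$ is invariant by $\alpha$ and by the flow of $Y$. Hence non-resonance depends
only on the restrictions of $Y$ and $\alpha$ to $E(\alpha)$.
\end{rem}

\begin{rem}
\label{rem:dense}
If $Y(p) \neq 0$ and $\Lambda$ is a dense subgroup of $\R$, then
$\{ \exp(tY)(p) : t \in \Lambda \}$ is infinite. An irrational morphism sends every finite index
subgroup of $L$ onto a dense subgroup of $\R$. Thus every point outside of
$E(\alpha) \cup \Sing(Y)$ has infinite $\alpha^{\lambda}$-orbit. If $(Y,\alpha)$ is
non-resonant, it follows that all finite $\alpha^{\lambda}$-orbits are contained in $\Sing(Y)$.
\end{rem}

\subsection{One fixed point actions on spheres}
\label{subsec:petrie}
The next theorem is due to Petrie \cite{Petrie} for homotopy spheres. For standard spheres it is
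a particular case of the main theorem of Laitinen and Morimoto \cite{LM}, which applies to all
finite groups that act on a disc without fixed points. By \cite{Oliver}, these include the
abelian groups with three non-cyclic Sylow subgroups.

\begin{teo}[\cite{Petrie, LM}]
\label{teo:petrie}
Let $p, q, r$ be distinct odd primes. Then $(\Z / pqr \Z)^{2}$ acts smoothly on some standard
sphere with exactly one global fixed point.
\end{teo}

\begin{defi}
Let $\cD$ be the set of dimensions of the standard spheres on which one of the groups in
Theorem \ref{teo:petrie} acts smoothly with exactly one global fixed point. We define
$d_{0} = \min \cD$ and $n_{0} = d_{0} + 2$.
\end{defi}

\begin{rem}
\label{rem:even}
Every non-trivial irreducible real representation of an abelian group of odd order is a complex
line on which the group acts by a character. So the components of the fixed point set of such a
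group have even codimension. In particular $\cD$ consists of even numbers. Finite group actions
on $\Sph^{2}$ are conjugate to orthogonal ones, hence $2 \notin \cD$ and $n_{0} \geq 6$.
\end{rem}

\begin{lem}
\label{lem:euclid}
Let $d \in \cD$, and let $\Gamma = (\Z / pqr \Z)^{2}$ act on $\Sph^{d}$ with one global fixed
point. Then $\Gamma$ acts on $\C^{d/2}$ without global fixed points, by diagonal unitary maps in
a neighborhood of $\{ |z| \geq 1 \}$.
\end{lem}
\begin{proof}
The action is linear in a chart centered at the fixed point, and by Remark \ref{rem:even} we can
suppose that it is diagonal and unitary there. By the disc theorem \cite{Palais}, there is a
diffeomorphism $\Sph^{d} \to \C^{d/2} \cup \{\infty\}$ whose expression on a small ball of this
chart is $z \mapsto z/|z|^{2}$. The inversion commutes with unitary maps. It remains to
conjugate by a homothety.
\end{proof}

\begin{lem}
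The set $\cD$ is infinite.
\end{lem}
\begin{proof}
For every $d$ there is a constant $C_{d}$ such that any finite group acting smoothly on the
closed $d$-dimensional ball has an orbit with at most $C_{d}$ elements \cite{Mun}. The action in
Lemma \ref{lem:euclid} preserves the closed unit ball, and all its orbits have at least
$\min(p,q,r)$ elements. Thus $\min(p,q,r) \leq C_{d}$, and the primes in Theorem
\ref{teo:petrie} are arbitrarily large.
\end{proof}

\section{The local model}
\label{sec:model}
This section is devoted to the next result. Its third property is the one that makes iteration
possible.

\begin{pro}
\label{pro:model}
Let $d \in \cD$. There exist a vector field $Y$ on $\R^{d}$ and an action $\alpha$ of $\Z^{2}$
preserving $Y$ such that:
\begin{enumerate}
\item $Y = J$ and $\alpha$ is trivial outside of a compact subset of $\{ |z| < 1/2 \}$;
\item $\Sing(Y)$ is finite and each of its $\alpha$-orbits has at least $3$ elements;
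\item the stabilizer of any $x \in \Sing(Y)$ acts trivially in a neighborhood of $x$;
\item $(Y,\alpha)$ is non-resonant.
\end{enumerate}
\end{pro}

We fix an action of $\Gamma$ as in Lemma \ref{lem:euclid} and a $\Gamma$-invariant Riemannian
metric on $\R^{d}$.

\subsection{Strata and normal tori}
Let $H_{1}, \hdots, H_{s}$ be the subgroups of $\Gamma$, listed so that their orders do not
increase. Let $S_{j}$ be the set of points of $B^{d}$ whose stabilizer is $H_{j}$. We define
\[ F_{0} = \{ |z| \geq 1 \}, \qquad F_{j} = F_{j-1} \cup S_{j}. \]
The sets $F_{j}$ are closed and $F_{s} = \R^{d}$. The stratum $S_{j}$ is an open subset of the
submanifold $\Fix(H_{j})$. It is $\Gamma$-invariant, the group $\Gamma / H_{j}$ acts freely on
it, and its components have even dimension.

Let $\nu_{j}$ be the normal bundle of $S_{j}$. We write its points as $(x,w)$, with
$x \in S_{j}$. Choose one character in each pair $\{ \kappa, \kappa^{-1} \}$ of non-trivial
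characters of $H_{j}$. None of them is real, so we obtain an orthogonal decomposition
\[ \nu_{j} = \bigoplus_{\kappa} \nu_{j,\kappa} \]
into Hermitian bundles, where $h \in H_{j}$ acts on $\nu_{j,\kappa}$ as the scalar $\kappa(h)$.
Let $T_{j} = \R^{k_{j}} / \Z^{k_{j}}$, where $k_{j}$ is the number of chosen characters. This
torus acts on $\nu_{j}$ by
\[ (t_{\kappa}) \cdot (x, (w_{\kappa})) = (x, (e^{2 \pi i t_{\kappa}} w_{\kappa})), \]
and $H_{j}$ acts on $\nu_{j}$ through a morphism $H_{j} \to T_{j}$.

The decomposition and the complex structures are determined by the action of $H_{j}$. Hence they
are preserved by $\Gamma$, which is abelian, and by the parallel transport of the normal
connection. We identify a $\Gamma$-invariant neighborhood of the zero section with a
neighborhood of $S_{j}$ by the exponential map.

\begin{defi}
\label{def:ext}
Let $Z$ be a $\Gamma$-invariant vector field on $S_{j}$. We denote by $\hat{Z}$ the vector field
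on $\nu_{j}$ that is the sum of the horizontal lift of $Z$ and the generator of the flow
$(x,w) \mapsto (x, e^{2 \pi i t} w)$.
\end{defi}

\begin{rem}
\label{rem:ext}
The vector field $\hat{Z}$ is invariant by $\Gamma$ and $T_{j}$. It projects to $Z$, it has
$|w|^{2}$ as a first integral, and its zeros are the points $(x,0)$ with $Z(x)=0$.
\end{rem}

\subsection{An invariant vector field with first integrals}
A $\Gamma$-invariant vector field is tangent to every stratum. We use the usual induction over
orbit types (cf. \cite{tD}), adding a first integral at every step.

\begin{lem}
\label{lem:field}
There exist a $\Gamma$-invariant vector field $Y$ on $\R^{d}$, equal to $J$ near $F_{0}$, and
$\Gamma$-invariant functions $\psi_{j}: S_{j} \to [0,1]$ with compact support, such that for any
$1 \leq j \leq s$ the restriction $Z_{j}$ of $Y$ to $S_{j}$ satisfies:
\begin{itemize}
\item[(a)] $\Sing(Z_{j})$ is finite, $\psi_{j} \equiv 1$ near $\Sing(Z_{j})$ and
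$Z_{j}(\psi_{j}) \equiv 0$;
\item[(b)] $Y = \hat{Z}_{j}$ in a neighborhood of $\supp \psi_{j}$ in $\R^{d}$.
\end{itemize}
\end{lem}
\begin{proof}
We construct $\Gamma$-invariant vector fields $Y_{j}$, defined near $F_{j}$, such that
$Y_{0} = J$, $Y_{j} = Y_{j-1}$ near $F_{j-1}$, and $Y_{j}$ satisfies (a) and (b) for the indices
$1, \hdots, j$. Then we set $Y = Y_{s}$.

Suppose that $Y_{j-1}$ is given. By (a), (b) and Remark \ref{rem:ext}, it has finitely many
zeros in $F_{j-1}$ and they are isolated. So it has no other zeros in a small neighborhood of
$F_{j-1}$. The complement in $S_{j}$ of an open neighborhood of $F_{j-1}$ is compact. Thus a
generic extension on the manifold $S_{j} / \Gamma$ provides a $\Gamma$-invariant vector field
$Z_{j}$ on $S_{j}$ that has finitely many zeros and is equal to $Y_{j-1}$ near $F_{j-1}$.

Let us define $\psi_{j}$ over a component $\Sigma$ of $S_{j} / \Gamma$. We set $\psi_{j} = 0$ if
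$\Sigma$ contains no zero of $Z_{j}$. There are finitely many other components, and we
distinguish three cases.

If $\dim \Sigma = 0$, we set $\psi_{j} = 1$.

Suppose $\dim \Sigma = 2$, and let $\tilde{\Sigma}$ be its preimage in $S_{j}$. Consider
$x \in B^{d} \setminus \tilde{\Sigma}$ in the closure of $\tilde{\Sigma}$. Then $x \in S_{i}$
for some $i<j$ with $H_{j} \subsetneq H_{i}$. The dimension of $\Fix(H_{i})$ at $x$ is $0$ or
$2$. In the latter case $\Fix(H_{i})$ would contain a neighborhood of $x$ in $\Fix(H_{j})$, and
hence points of $\tilde{\Sigma}$, which is impossible. So $x$ is an isolated point of $S_{i}$,
and it is one of the finitely many zeros of $Y_{j-1}$. By (a) and (b), the distance to $x$ is a
first integral of $Y_{j-1}$ near $x$. The remaining points of the closure of $\tilde{\Sigma}$
that are not in $\tilde{\Sigma}$ lie on the unit sphere, and near it $|z|$ is a first integral
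of $Y_{j-1}$. We choose small disjoint neighborhoods of the points $x$ and of the unit sphere. We
define $\psi_{j}$ on $\tilde{\Sigma}$ to be $1$ outside of them. Inside them, $\psi_{j}$ is a
cutoff function of the corresponding first integral that vanishes near $x$, respectively near
the sphere. We use the same cutoff function for all the points $x$.

Suppose $\dim \Sigma \geq 4$. A closed ball has Euler characteristic $1$, and a regular
neighborhood of a figure eight has Euler characteristic $-1$. So there is a disjoint union
$R \subset \Sigma$ of such sets with $\chi(R)$ equal to the index of $Z_{j}$ on $\Sigma$. The
set $\Sigma \setminus R$ is connected. By Remark \ref{rem:tangent} and Lemma \ref{lem:hopf}, we
can modify $Z_{j}$ in a compact subset of $\Sigma$ so that it is non-singular and tangent to the
levels on a collar of $\partial R$, and so that its zeros in $\Sigma$ are finitely many and
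belong to $R$. We define $\psi_{j}$ as $0$ outside of $R$, as a function of the level on the
collar, and as $1$ on the rest of $R$.

Now (a) holds. Let $U$ be a $\Gamma$-invariant neighborhood of $F_{j-1}$, disjoint from
$\supp \psi_{j}$, such that $Y_{j-1}$ is defined on $U$ and is equal to $Z_{j}$ on
$U \cap S_{j}$. Let $\sigma$ be a $\Gamma$-invariant function with support in $U$ that is equal
to $1$ near $F_{j-1}$. Then
\[ Y_{j} = \sigma Y_{j-1} + (1 - \sigma) \hat{Z}_{j} \]
is defined near $F_{j}$, restricts to $Z_{j}$ on $S_{j}$ and satisfies (b).
\end{proof}

\subsection{Proof of Proposition \ref{pro:model}}
Let $Y$ and $\psi_{1}, \hdots, \psi_{s}$ be given by Lemma \ref{lem:field}. The supports of the
functions $\psi_{j}$ are pairwise disjoint compact subsets of $B^{d}$. Hence, for $\delta > 0$
small enough, the sets
\[ K_{j} = \{ (x,w) \in \nu_{j} : x \in \supp \psi_{j}, \ |w| \leq \delta \} \]
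are pairwise disjoint compact subsets of $B^{d}$ and $Y = \hat{Z}_{j}$ near $K_{j}$. Let
$\eta: [0,\infty) \to [0,1]$ be equal to $1$ near $0$ and to $0$ on $[\delta/2, \infty)$. We
define
\[ \Psi_{j}(x,w) = \psi_{j}(x) \, \eta(|w|) \]
on $K_{j}$, and we extend it by $0$ to $\R^{d}$.

We treat the neighborhood of infinity in the same way, as the case $j=0$. We set
$H_{0} = \Gamma$ and consider $\nu_{0} = \C^{d/2}$ as a bundle over a point, with $Z_{0} = 0$ and
$w=z$. The torus $T_{0} = \R^{k_{0}} / \Z^{k_{0}}$, $k_{0} = d/2$, acts diagonally. Let
$\Psi_{0}$ be a function of $|z|$ with values in $[0,1]$, equal to $0$ for $|z| \leq 2$ and to
$1$ for $|z| \geq 3$.

For any $0 \leq j \leq s$, the function $\Psi_{j}$ is a $\Gamma$-invariant first integral of
$Y$. The torus $T_{j}$ acts near $\supp \Psi_{j}$, preserving $\Psi_{j}$ and $Y$ and commuting
with $\Gamma$. The supports of $\Psi_{0}, \hdots, \Psi_{s}$ are pairwise disjoint.

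Fix a surjective morphism $\gamma: \Z^{2} \to \Gamma$ and denote $L_{j} = \gamma^{-1}(H_{j})$.
The morphism $L_{j} \to H_{j} \to T_{j}$ has finite image and $L_{j}$ is free abelian, so it
lifts to a morphism $L_{j} \to \Q^{k_{j}}$. Since $L_{j}$ has finite index in $\Z^{2}$, the lift
extends to a morphism $\theta_{j}: \Z^{2} \to \Q^{k_{j}}$. We define
\[ \tau_{j}(v)(p) = (- \Psi_{j}(p) \, \theta_{j}(v)) \cdot p \]
for $p \in \supp \Psi_{j}$, and $\tau_{j}(v)(p) = p$ otherwise. The previous paragraph shows
that $\tau_{0}, \hdots, \tau_{s}$ are smooth actions of $\Z^{2}$ that preserve $Y$ and commute
with each other and with $\Gamma$. Thus
\[ \alpha(v) = \gamma(v) \circ \tau_{0}(v) \circ \hdots \circ \tau_{s}(v) \]
is an action of $\Z^{2}$ that preserves $Y$. By construction, we have
\begin{equation}
\label{equ:twist}
\alpha(v)(p) = ((1 - \Psi_{j}(p)) \, \theta_{j}(v)) \cdot p
\qquad \text{for all } v \in L_{j} \text{ and } p \in \supp \Psi_{j}.
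\end{equation}

Since $L_{0} = \Z^{2}$, the action $\alpha$ is trivial on $\{ |z| \geq 3 \}$. So property (1)
holds after conjugating by a homothety, which does not affect the other properties.

The set $\Sing(Y)$ is finite by Lemma \ref{lem:field}, and its points are fixed by all the
actions $\tau_{i}$. Hence the stabilizer of $x \in \Sing(Y) \cap S_{j}$ for $\alpha$ is $L_{j}$.
We have $H_{j} \neq \Gamma$ because $\Gamma$ has no global fixed points. Since $\Gamma$ has odd
order, the index of $L_{j}$ is at least $3$. This proves (2). Moreover $\Psi_{j} \equiv 1$ near
$x$, so (3) follows from Equation (\ref{equ:twist}).

Let us show (4). Consider $p \in E(\alpha)$. The actions $\alpha$ and $\gamma$ coincide outside
of the supports of the functions $\Psi_{j}$, and also at the points of these supports with
$w=0$. Hence $p = (x,w) \in \supp \Psi_{j}$ for some $0 \leq j \leq s$, and $w \neq 0$. Suppose
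that $\lambda$ is irrational and that the $\alpha^{\lambda}$-orbit of $p$ is finite. Then there
is a finite index subgroup $L$ of $L_{j}$ such that $\alpha^{\lambda}(L)$ fixes $p$. By
projecting to the base of $\nu_{j}$, we get $\exp(\lambda(v) Z_{j})(x) = x$ for any $v \in L$.
Since $\lambda(L)$ is dense, $Z_{j}(x) = 0$. So the flow of $\hat{Z}_{j}$ acts on the fiber over
$x$ as multiplication by $e^{2 \pi i t}$. Choose a component $w_{\kappa} \neq 0$ of $w$ and let
$\theta_{j,\kappa}$ be the corresponding component of $\theta_{j}$. Equation (\ref{equ:twist})
implies
\[ \lambda(v) + (1 - \Psi_{j}(p)) \, \theta_{j,\kappa}(v) \in \Z \qquad \forall v \in L. \]
The morphism $\theta_{j,\kappa}: L \to \Q$ vanishes at some $v \neq 0$, since $L$ has rank $2$.
We obtain $\lambda(v) \in \Z$, a contradiction. \qed

\section{Replacement of tubes}
\label{sec:replace}
From now on, $n \geq n_{0}$ is a fixed even number.

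\begin{defi}
\label{def:tube}
A {\it standard tube} is a product $Q \times B^{d}$, where $d \in \cD$, $d \leq n$, and $Q$ is a
closed connected manifold of dimension $n-d$ that is a point or has even Euler characteristic.
Its {\it inner part} is $Q \times \{ |z| < 1/2 \}$.

A {\it tube} in an $n$-manifold is an open subset $N$ together with a diffeomorphism
$\varphi_{N}$ from a standard tube onto $N$. We require that $\varphi_{N}$ extends to an
embedding of $Q \times \overline{B^{d}}$ in the interior of the manifold.
\end{defi}

\begin{defi}
Let $\cN$ be a finite family of tubes with pairwise disjoint closures. It is {\it adapted} to a
vector field $Y$ if its union contains $\Sing(Y)$ and $\varphi_{N}^{*} Y = J$ for any
$N \in \cN$. A diffeomorphism $f$ {\it permutes} $\cN$ if for any $N \in \cN$ we have
$f(N) \in \cN$ and $\varphi_{f(N)} = f \circ \varphi_{N}$.
\end{defi}

Notice that if $f$ permutes $\cN$ and $f(N) = N$, then $f$ is the identity map on $N$.

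\begin{lem}
\label{lem:tubes}
Let $W$ be a connected $n$-manifold without boundary and $O \subset W$ an open ball. Let $X$ be
a vector field on $W$ with $\Sing(X)$ compact. Suppose that $\ind(X)$ is even or $n \in \cD$.
Then there exists a vector field, equal to $X$ outside of a compact set, that has an adapted
family of tubes contained in $O$.
\end{lem}
\begin{proof}
Denote $q = n - d_{0}$. It is even and $q \geq 2$. Let $Q_{+} = \Sph^{q}$, and let $Q_{-}$ be
the boundary of a regular neighborhood of a figure eight in $\R^{q+1}$. We have
$\chi(Q_{\pm}) = \pm 2$. Both are connected hypersurfaces of $\R^{q+1}$, so they embed in $O$
with trivial normal bundle of rank $d_{0}$. If $n \in \cD$ then $B^{n}$ is also a standard tube,
of Euler characteristic $1$. Hence there is a finite family of tubes with disjoint closures in
$O$ such that the union $R$ of these closures satisfies $\chi(R) = \ind(X)$.

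The cores of the tubes have codimension at least $2$, so $W \setminus R$ is connected. The
vector field given by $J$ near each component of $R$ has index $\chi(R)$ by Remark
\ref{rem:tangent}. We conclude by Lemma \ref{lem:hopf}.
\end{proof}

\begin{pro}
\label{pro:replace}
Let $N = Q \times B^{d}$ be a standard tube. There exist a vector field $Y$ on $N$, an action
$\beta$ of $\Z^{2}$ preserving $Y$, and a family $\cN$ of tubes adapted to $Y$ such that:
\begin{enumerate}
\item outside of a compact subset of the inner part of $N$, which contains the tubes of $\cN$,
we have $Y=J$ and $\beta$ is trivial;
\item $\beta$ permutes $\cN$, and every orbit of tubes has at least $3$ elements;
\item $(Y,\beta)$ is non-resonant.
\end{enumerate}
The tubes of $\cN$ can be chosen of arbitrarily small diameter.
\end{pro}
\begin{proof}
Let $(X,\alpha)$ be the pair provided by Proposition \ref{pro:model}. We define
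$\beta(v) = \mathrm{Id}_{Q} \times \alpha(v)$ and $Y' = (0,X)$. The pair $(Y',\beta)$ is
non-resonant.

Choose a point $x$ in each $\alpha$-orbit of $\Sing(X)$, and a small open ball $D_{x}$ around
$x$ on which the stabilizer of $x$ acts trivially. We can suppose that the distinct images of
these balls by $\alpha$ have pairwise disjoint closures, contained in $\{ |z| < 1/2 \}$. The
index of $Y'$ on $W_{x} = Q \times D_{x}$ is the product of $\chi(Q)$ and the index of $X$ at
$x$. It is even unless $Q$ is a point, and in that case $n = d \in \cD$. So we can apply Lemma
\ref{lem:tubes} to $Y'$ on $W_{x}$.

We transport the new vector field and its tubes to all the images of $W_{x}$ by $\beta$. This is
well-defined, since the stabilizer of $W_{x}$ acts trivially on it. We obtain a $\beta$-invariant
vector field $Y$ and an adapted family $\cN$ satisfying (1) and (2). The modification takes place
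at points with finite $\beta$-orbit, so (3) follows from Remark \ref{rem:E}. Finally, $W_{x}$ has
finitely many images and $\beta$ is fixed before the ball $O \subset W_{x}$ of Lemma
\ref{lem:tubes} is chosen. Hence all the tubes are small if these balls are small.
\end{proof}

\begin{rem}
\label{rem:start}
Let $M$ be an admissible manifold of dimension $n$. Fix an open set $O$, diffeomorphic to
$\R^{n}$, in the interior of $M$. By Remark \ref{rem:tangent} and Lemma \ref{lem:tubes}, applied
to the interior of $M$, there is a vector field $Y_{0}$ on $M$, tangent to $\partial M$, with an
adapted family $\cN_{0}$ of tubes contained in $O$. This is the starting point of all our
constructions.
\end{rem}

\begin{rem}
\label{rem:isotopy}
The group of isotopy classes of compactly supported diffeomorphisms of $\R^{n}$ is finite for
$n \geq 5$. Indeed, it is isomorphic to the group of homotopy $(n+1)$-spheres \cite{Cerf}, which
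is finite \cite{KM}. Let $b_{n}$ be its order. Suppose that every element of a group
$G \subset \Diff^{\infty}(M)$ is the composition of an element of a flow and a diffeomorphism
with compact support in $O$. Then $G \cap \Diff_{0}^{\infty}(M)$ has index at most $b_{n}$
in $G$.
\end{rem}

\section{Proof of Theorem \ref{teo:A}}
\label{sec:A}
\subsection{The inductive construction}
We construct vector fields $Y_{k}$ on $M$, adapted families $\cN_{k}$ and abelian groups
$\{ \mathrm{Id} \} = A_{0} \subset A_{1} \subset \hdots$ of diffeomorphisms such that:
\begin{itemize}
\item $A_{k}$ preserves $Y_{k}$ and permutes $\cN_{k}$;
\item every $A_{k}$-orbit in $\cN_{k}$ has at least $3^{k}$ elements.
\end{itemize}
The case $k=0$ is Remark \ref{rem:start}.

Suppose that step $k$ is done. For every standard tube that occurs in $\cN_{k}$, we fix the
objects provided by Proposition \ref{pro:replace}, and we transport them to each $N \in \cN_{k}$
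by $\varphi_{N}$. We obtain a vector field $Y_{k+1}$, equal to $Y_{k}$ outside of the inner parts
of the tubes of $\cN_{k}$, an adapted family $\cN_{k+1}$, and an action $\beta_{k+1}$ of $\Z^{2}$
on $M$ supported in those inner parts.

Since $A_{k}$ permutes $\cN_{k}$, it commutes with $\beta_{k+1}$, preserves $Y_{k+1}$ and
permutes $\cN_{k+1}$. So $A_{k+1} = \langle A_{k}, \beta_{k+1}(\Z^{2}) \rangle$ is abelian and
has the first property. The $A_{k+1}$-orbit of a tube of $\cN_{k+1}$ has at least $3$ elements
inside each of at least $3^{k}$ tubes of $\cN_{k}$. This gives the second property.

\subsection{A smooth limit vector field}
\label{subsec:limit}
Let $u: [0,1] \to [0,1]$ be a smooth function that vanishes exactly on $[0,1/2]$ and is equal to
$1$ near $1$. We define $u_{k}: M \to [0,1]$ as $u(|z|)$ in the coordinates of each tube of
$\cN_{k}$, and as $1$ elsewhere. The vector field $u_{k} Y_{k}$ is invariant by $A_{k}$. It is
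also invariant by $\beta_{l}$ for any $l > k$, since $u_{k}$ vanishes on the support of
$\beta_{l}$. Hence it is invariant by the abelian group $A = \bigcup_{k \geq 0} A_{k}$.

Choose numbers $\epsilon_{k} > 0$ with $\epsilon_{k} \leq 2^{-k}$ and
$\epsilon_{k} \| u_{k} Y_{k} \|_{C^{k}} \leq 2^{-k}$. Then
\begin{equation}
\label{equ:limit}
Y = \sum_{k \geq 0} \epsilon_{k} u_{k} Y_{k}
\end{equation}
is an $A$-invariant $C^{\infty}$ vector field, tangent to $\partial M$.

Suppose $u_{k}(p) > 0$ for some $k$, and choose $k$ minimal. Then
$Y_{l}(p) = Y_{k}(p) \neq 0$ for any $l \geq k$, and $Y(p)$ is a positive multiple of
$Y_{k}(p)$. On the other hand, $u_{k}$ vanishes on the tubes of $\cN_{k+1}$. We deduce
\begin{equation}
\label{equ:sing}
\Sing(Y) = \bigcap_{k \geq 0} \ \bigcup_{N \in \cN_{k}} N .
\end{equation}

\subsection{End of the proof}
The group
\[ G = \langle A, \exp(Y), \exp(\sqrt{2} \, Y) \rangle \]
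is countable and abelian. The orbit of any point outside of $\Sing(Y)$ is infinite by Remark
\ref{rem:dense}. By Equation (\ref{equ:sing}), the orbit of a point of $\Sing(Y)$ meets at least
$3^{k}$ pairwise disjoint tubes for every $k$, so it is infinite as well. Finally,
$G \cap \Diff_{0}^{\infty}(M)$ has finite index in $G$ by Remark \ref{rem:isotopy}. Therefore it
has no finite orbit. \qed

\section{Proof of Theorems \ref{teo:B} and \ref{teo:C}}
\label{sec:B}
\subsection{The inductive construction}
We construct vector fields $Y_{k}$, adapted families $\cN_{k}$ and actions $\alpha_{k}$ of
$\Z^{2}$ on $M$, with compact support in $O$, such that:
\begin{itemize}
\item $\alpha_{k}$ preserves $Y_{k}$ and permutes $\cN_{k}$;
\item every $\alpha_{k}$-orbit in $\cN_{k}$ has at least $3^{k}$ elements;
\item $(Y_{k},\alpha_{k})$ is non-resonant.
\end{itemize}
We start with Remark \ref{rem:start} and the trivial action $\alpha_{0}$.

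Suppose that step $k$ is done. We set $Y_{k+1} = Y_{k}$ and $\alpha_{k+1} = \alpha_{k}$ outside
of the tubes of $\cN_{k}$. Choose a tube $N$ in each $\alpha_{k}$-orbit of $\cN_{k}$. Its
stabilizer $L$ has finite index $r \geq 3^{k}$ in $\Z^{2}$, so it is isomorphic to $\Z^{2}$.
Proposition \ref{pro:replace} provides a vector field on $N$, a family of tubes and an action
$\beta$ of $L$ on $N$.

Let $v_{1} = 0, v_{2}, \hdots, v_{r}$ be representatives of $\Z^{2} / L$ and denote
$N_{i} = \alpha_{k}(v_{i})(N)$. We define $Y_{k+1}$ and $\cN_{k+1}$ on $N_{i}$ by transporting
the new vector field and tubes of $N$ by $\alpha_{k}(v_{i})$. Given $v \in \Z^{2}$, we define
\[ \alpha_{k+1}(v)_{|N_{i}} =
\alpha_{k}(v_{j}) \circ \beta(v_{i} + v - v_{j}) \circ \alpha_{k}(v_{i})^{-1}, \]
where $j$ is determined by $v_{i} + v - v_{j} \in L$. This is the action of $\Z^{2}$ induced by
$\beta$. It sends $N_{i}$ to $N_{j}$, as $\alpha_{k}(v)$ does. Since $\alpha_{k}(L)$ is trivial
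on $N$, the maps $\alpha_{k+1}(v)$ and $\alpha_{k}(v)$ coincide on $N_{i}$ outside of its inner
part. Thus $\alpha_{k+1}$ is a smooth action on $M$. It preserves $Y_{k+1}$ and permutes
$\cN_{k+1}$. The orbit of a new tube contained in $N$ has at least $3r \geq 3^{k+1}$ elements.

Let us check non-resonance. Let $p \in E(\alpha_{k+1})$ and let $\lambda$ be irrational. If $p$
is outside of the tubes of $\cN_{k}$ then $p \in E(\alpha_{k})$. The set $E(\alpha_{k})$ is
disjoint from these tubes, so the old and the new pair coincide on it. By Remark \ref{rem:E},
the $\alpha_{k+1}^{\lambda}$-orbit of $p$ is infinite. Otherwise, up to replacing $p$ with its
image by some $\alpha_{k+1}(v)$, we can suppose that $p$ belongs to one of the chosen tubes $N$.
Then $p \in E(\beta)$. The restriction of $\lambda$ to $L$ is irrational, so the orbit of $p$ by
$\alpha_{k+1}^{\lambda}(L)$ is infinite by Proposition \ref{pro:replace}.

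\subsection{Proof of Theorem \ref{teo:B}}
Fix the irrational morphism $\lambda(a,b) = \sqrt{2} \, a + \sqrt{3} \, b$. By Remark
\ref{rem:dense}, any finite orbit of $\alpha_{k}^{\lambda}$ is contained in $\Sing(Y_{k})$. On
this set $\alpha_{k}^{\lambda}$ coincides with $\alpha_{k}$. Since $\Sing(Y_{k})$ is contained
in the tubes of $\cN_{k}$, every orbit of $\alpha_{k}^{\lambda}$ has at least $3^{k}$ elements.

By Remark \ref{rem:isotopy}, there is a subgroup $L$ of $\Z^{2}$, of index at most $b_{n}$, such
that $\alpha_{k}^{\lambda}(L) \subset \Diff_{0}^{\infty}(M)$. Its orbits have at least
$3^{k} / b_{n}$ elements. We choose $k$ with $3^{k} > m \, b_{n}$ and define $f$ and $g$ as the
images of a basis of $L$. \qed

\subsection{Proof of Theorem \ref{teo:C}}
By Proposition \ref{pro:replace}, we can carry out the construction so that the tubes of
$\cN_{k}$ have diameter at most $2^{-k}$ for $k \geq 1$. Given $l \geq k \geq 1$ and
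$v \in \Z^{2}$, the maps $\alpha_{l}(v)$ and $\alpha_{k}(v)$ coincide outside of the tubes of
$\cN_{k}$ and induce the same permutation of these tubes. Hence their distance is at most
$2^{-k}$. So $\alpha_{k}(v)$ converges uniformly for every $v$, and the limit $\alpha$ is an
action of $\Z^{2}$ by homeomorphisms.

We define $Y$ by Equation (\ref{equ:limit}), with $\epsilon_{k} = c_{k} - c_{k+1}$, where
$(c_{k})$ is a sequence of rational numbers decreasing to $0$ fast enough. As in section
\ref{subsec:limit}, $Y$ is smooth and $K = \Sing(Y)$ is given by Equation (\ref{equ:sing}). The
set $K$ is compact, totally disconnected and $\alpha$-invariant. The action $\alpha_{l}$
preserves $u_{k} Y_{k}$ if $l \geq k$. Near any point of $M \setminus K$ we have
$\alpha = \alpha_{l}$ for all large $l$. Thus $\alpha$ is smooth and preserves $Y$ on
$M \setminus K$. Since the flow of $Y$ is trivial on $K$, it commutes with $\alpha$ on $M$. With
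$\lambda$ as above, we obtain an action
\[ \rho(v) = \exp(\lambda(v) Y) \circ \alpha(v) \]
of $\Z^{2}$ by homeomorphisms that is smooth on $M \setminus K$.

The $\rho$-orbit of a point of $K$ meets at least $3^{k}$ tubes of $\cN_{k}$ for every $k$, so
it is infinite. Consider $p \notin K$, and let $k$ be minimal such that $p$ is outside of the
tubes of $\cN_{k}$. If the $\alpha$-orbit of $p$ is finite then its $\rho$-orbit is infinite, as
in Remark \ref{rem:dense}. Otherwise $k \geq 1$, and $p$ belongs to the intersection $E$ of
$E(\alpha_{k})$ with the union of the tubes of $\cN_{k-1}$.

The set $E$ is invariant by $\alpha_{k}$ and by the flow of $Y_{k}$. It is contained in the
inner parts of the tubes of $\cN_{k-1}$ and is disjoint from the tubes of $\cN_{k}$. Hence on
$E$ we have $u_{l} = 0$ for $l < k$ and $u_{l} = 1$ for $l \geq k$. It follows that
$Y = c_{k} Y_{k}$ and $\alpha = \alpha_{k}$ on $E$, so that $\rho = \alpha_{k}^{c_{k} \lambda}$
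on $E$. The morphism $c_{k} \lambda$ is irrational and $(Y_{k},\alpha_{k})$ is non-resonant.
Therefore the $\rho$-orbit of $p$ is infinite. We define $f = \rho(1,0)$ and $g = \rho(0,1)$.
\qed

\end{document}
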